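# Polarized manifolds of small degree and singularities of small multiplicity

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $(V,L)$ be a polarized manifold, that is, a smooth complex projective variety $V$ of dimension $n$ with an ample line bundle $L$. Its degree is $d=L^n$, and its Kodaira energy is
$$\kappa\epsilon(V,L)=-\inf\{t\in\mathbb Q\mid \kappa(K_V+tL)\ge 0\}.$$
Fujita [F1] laid the ground for classifying polarized varieties by this invariant. His results and conjectures concern the negative range, where finiteness comes from the boundedness of Fano varieties; see [BCHM], [D], [HL] for later work. He also observed that every positive rational number is a Kodaira energy.

In this paper we obtain a complete classification, for all values of the energy, when $L$ is spanned and $d$ is small compared with $n$. It follows from a theorem on arbitrary normal singularities. Put
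$$b(d)=(d-1)\lfloor\log_2d\rfloor .$$

In §2 we prove that *an isolated normal singularity of multiplicity $d$ and dimension greater than $4b(d)$ is a complete intersection.* Nothing is assumed about its depth or its equations. More generally, on a normal variety whose points have multiplicity at most $d$, the locus of points that are not complete intersections is either empty or of codimension at most $4b(d)$.

In §3 we apply this to cones. *If $L$ is spanned and $n\ge4b(d)$, then $(V,L)$ is a weighted complete intersection.* The possible types do not depend on $n$, and the Kodaira energy is an integer determined by the type. In particular, for a smooth cover $\pi:V\to\mathbb P^n$ of degree $d$ with $n\ge 4b(d)$, the bundle $\pi_*\mathcal O_V$ splits.

For very ample $L$, theorems of this kind go back to Barth–Van de Ven [BV] and Hartshorne [Ha]. In that case the degree bounds the degrees of the equations. Here it does not, as double covers already show. Lazarsfeld [L] proved that a smooth cover of $\mathbb P^n$ of degree $d$ has the cohomology of $\mathbb P^n$ in degrees at most $n+1-d$. He also described the triple covers for $n\ge4$; see [F2] as well, and [CE] for partial results when $d=4$. As far as I know, the splitting of $\pi_*\mathcal O_V$ was open for every $d\ge4$. The closest local results known to me are Flenner's Babylonian tower theorems [Fl], and Huneke's theorem [Hu] that multiplicity $d$ together with Serre's condition $S_d$ implies the Cohen–Macaulay property.

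The proof presents the singularity as a cover of a smooth germ and studies its most degenerate fibre away from the origin. This fibre is a complete intersection, so its automorphism group is solvable up to finite index. The bundle of algebras therefore has a solvable structure group along a subvariety of small codimension. After reduction modulo $p$, this forces the whole bundle to be trivial. The tools are collected in §1.

The bound on the dimension is optimal up to a factor $O(\log d)$; see (3.5). I have not been able to remove that factor. The method does not prove Hartshorne's conjecture, in which the codimension is fixed and the degree is arbitrary.

## §1. Preliminaries

**(1.1)** Varieties are irreducible and defined over $\mathbb C$, unless another field is named. Multiplicity means the Hilbert–Samuel multiplicity of the maximal ideal.

For a local ring $(S,\mathfrak n)$ and an $S$-algebra $B$, we write
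$$U_B=\operatorname{Spec}B\setminus V(\mathfrak nB).$$
Thus $U=U_S$ is the punctured spectrum of $S$. If $H^i_{\mathfrak n}(B)=0$ for $i\le2$, then $H^0(U_B,\mathcal O)=B$ and $H^1(U_B,\mathcal O)=0$.

**(1.2)** Let $Q$ be a commutative $\mathbb C$-algebra of finite dimension $d$. It is a *complete intersection* if each of its local factors has the form
$$Q'=\mathbb C[[y_1,\dots,y_e]]/(f_1,\dots,f_e).$$
We may take $f_j\in(y)^2$, and then $\dim Q'\ge 2^e$. The Jacobian matrix gives an exact sequence
$$0\to\operatorname{Der}(Q')\to Q'^{\,e}\to Q'^{\,e}\to T^1_{Q'}\to0 ,$$
where $T^1$ is the space of first order deformations. In characteristic zero a derivation of $Q'$ preserves the maximal ideal, so $\dim\operatorname{Der}(Q')\le e(\dim Q'-1)$. Summing over the local factors, we get
$$\dim T^1_Q=\dim\operatorname{Aut}(Q)\le b(d).$$

Consider the scheme of commutative, associative, unital algebra structures on $\mathbb C^d$. Let $T$ be its open subscheme of complete intersections. Deformations of a complete intersection are unobstructed, so $T$ is smooth. The group $G=GL_d$ acts on $T$. The stabilizer of $Q$ is $\operatorname{Aut}(Q)$, and the normal space to its orbit is $T^1_Q$. Hence *$T$ is smooth of pure dimension $d^2$, and every orbit has codimension at most $b(d)$.*

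**(1.3)** The next statement was conjectured by Halperin. It is due to Kraft–Procesi [KP] in the homogeneous case, and to Schulze [S] and Perepechko [P] in general. We include a short proof.

**Lemma.** *If $Q$ is a complete intersection as in (1.2), then the identity component of $\operatorname{Aut}(Q)$ is solvable.*

*Proof.* The identity component fixes the idempotents, so we may assume that $Q$ is local, with maximal ideal $\mathfrak m$ and embedding dimension $e$. If the assertion fails, $SL_2$ acts nontrivially on $Q$.

A stable complement of $\mathfrak m^2$ in $\mathfrak m$ gives an equivariant presentation $Q=\mathbb C[y_1,\dots,y_e]/I$ with $I\subset(y)^2$. A stable complement of $(y)I$ in $I$ has dimension $e$. We thus obtain an equivariant polynomial map $f:E\to F$ between two representations of dimension $e$, with $E$ nontrivial. The map has no constant or linear terms, and the origin is an isolated zero of it. Therefore
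$$f(E')\subset F'\ \Longrightarrow\ \dim E'\le\dim F' \tag{$*$}$$
for linear subspaces $E'\subset E$ and $F'\subset F$.

Denote the weight spaces by $E_i$ and $F_i$, and let $\lambda$ be the least positive weight of $E$. Every term of $f$ has degree at least two, so
$$f(E_{>0})\subset F_{\ge2\lambda},\qquad f(E_0)\subset F_0,\qquad f(E_{<0})\subset F_{\le-2\lambda}.$$
Since $\dim E=\dim F$, equality holds in $(*)$ in all three cases, and $F=F_{\le-2\lambda}\oplus F_0\oplus F_{\ge2\lambda}$. In particular $F$ is nontrivial and $F_1=0$. Hence $F_2\ne0$, which forces $\lambda=1$.

Let $N\subset SL_2$ be the upper unipotent subgroup. Then $f(E^N)\subset F^N$, while
$$\dim E^N=\dim E_0+\dim E_1>\dim F_0=\dim F^N.$$
This contradicts $(*)$. ∎

**(1.4)** We need two known results on subvarieties of small codimension.

*Fact* (a) (Grothendieck [G; XIII, 2.1]). *Let $R$ be a complete noetherian local domain, and let $f_1,\dots,f_k$ be non-units with $k\le\dim R-2$. Then the punctured spectrum of $R/(f_1,\dots,f_k)$ is connected.*

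*Fact* (b). *Let $\overline Z$ be a closed subvariety of codimension $h$ in a smooth variety $W$ of dimension $m\ge\max(4h+1,5)$. Then the link of $\overline Z$ at any point has $H^2(\,\cdot\,,\mathbb Q)=0$.*

Statement (b) is clear for $h=0$. For $h>0$, Faltings [Fa] proves that $\mathcal H^i_{\overline Z}(\mathcal O_W)=0$ for $i>m-\lfloor(m-1)/h\rfloor$, hence for $i>m-4$. By Ogus [O; 2.13], this implies $H^i_{\{z\}}(\overline Z,\mathbb C)=0$ for $i\le3$ and every closed point $z$. The case $i=3$ is (b).

**(1.5) Lemma.** *Let $S$ be the henselization of $\mathbb C[t_1,\dots,t_m]$ at the origin. Let $\mathfrak p\subset S$ be a prime of height $h$, with $m\ge2h+2$. Then every finite étale cover of $Z=U_{S/\mathfrak p}$ has a section.*

*Proof.* We follow the argument of Fulton–Hansen [FH]. Let $Z'$ be an irreducible component of the cover, with its reduced structure. It is finite, unramified and surjective over $Z$. By Zariski's Main Theorem, $Z'=U_R$ for a domain $R$ finite over $S$.

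The ring $R$ is local, henselian and excellent, so $\hat R$ is a domain. A product of analytically irreducible germs is analytically irreducible. Hence $\hat R\,\hat\otimes_{\mathbb C}\hat R$ is a domain, of dimension $2(m-h)\ge m+2$.

Apply (1.4a) to the $m$ elements $t_i\otimes1-1\otimes t_i$. The resulting connected scheme maps onto $Z'\times_ZZ'$, which is therefore connected. The diagonal of $Z'\times_ZZ'$ is open and closed, because $Z'\to Z$ is unramified and separated. So the diagonal is everything.

Thus $Z'\to Z$ is a finite monomorphism, hence a closed immersion. It is surjective and $Z$ is reduced, so it is an isomorphism. ∎

**(1.6) Lemma.** *Let $\overline Z\subset W$ be as in (1.4b), let $o\in\overline Z$, and let $\mathcal L$ be a line bundle on $\overline Z\setminus\{o\}$. Let $g:\widetilde Z\to\overline Z$ be a projective resolution such that $D=g^{-1}(o)_{\rm red}$ is a divisor with smooth components. Then there is a line bundle $\mathcal M$ on $\widetilde Z$ that is numerically trivial on $D$ and agrees with a positive power of $g^*\mathcal L$ outside $D$.*

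*Proof.* Extend $g^*\mathcal L$ to a line bundle $\mathcal M'$ on $\widetilde Z$. Let $\Omega$ be a small conical neighborhood of $o$ in $\overline Z$. By (1.4b), the rational class $c_1(\mathcal M')$ vanishes on $g^{-1}(\Omega)\setminus D$. On $g^{-1}(\Omega)$ it therefore comes from $H^2_D(g^{-1}(\Omega),\mathbb Q)$, which is spanned by the classes of the components $D_k$ of $D$.

So there are integers $r>0$ and $c_k$ such that $\mathcal M=\mathcal M'^{\otimes r}(-\sum c_kD_k)$ has zero rational Chern class on $g^{-1}(\Omega)$. This bundle has the required properties. ∎

**(1.7)** In characteristic $p>0$ we use the following results.

*Fact* (a) (Hochster–Huneke [HH]; see [BH; 8.5.3] for the completion). *Let $(R,\mathfrak m)$ be a complete noetherian local domain of characteristic $p$. Let $R^+$ be its integral closure in an algebraic closure of its fraction field, and let $B$ be the $\mathfrak m$-adic completion of $R^+$. Then $\mathfrak mB\ne B$, and every system of parameters of $R$ is a regular sequence on $B$. In particular $H^i_{\mathfrak m}(B)=0$ for $i<\dim R$.*

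*Fact* (b) (Cascini–Tanaka [CT; Theorem 1.1]). *Let $g$ be a projective morphism of varieties in characteristic $p$. A line bundle that is semiample on every fibre of $g$, including the fibres over non-closed points, is $g$-semiample.*

*Fact* (c) (see [Ke; 2.16]). *A numerically trivial line bundle on a projective scheme over $\overline{\mathbb F}_p$ has finite order.*

**(1.8)** The last tool is a variant of Horrocks' criterion [Ho], in which the linear section is replaced by an arbitrary complete algebra of depth at least three. Its proof uses reduction to the diagonal, as in Auslander's work on the rigidity of Tor [Au]. The use of $R^+$ to supply missing depth in a Lefschetz problem appears in Bhatt–de Jong [BJ].

**Freeness Lemma.** *Let $S=k[[t_1,\dots,t_m]]$, where $k$ is a field, and let $\mathfrak n$ be its maximal ideal. Let $M$ be a finitely generated reflexive $S$-module that is locally free on $U$. Let $B$ be an $\mathfrak n$-adically complete $S$-algebra with $\mathfrak nB\ne B$ and $H^i_{\mathfrak n}(B)=0$ for $i\le2$. If the pull-back $M_B$ of $M$ to $U_B$ is a trivial bundle, then $M$ is free.*

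*Proof.* Let $d$ be the rank of $M$. We first show that
$$M\otimes_SB\longrightarrow H^0(U_B,M_B)\cong B^d \tag{1.8.1}$$
is surjective.

Let $P$ be the dual of a finite free resolution of $M^\vee$. It is a bounded complex of finite free modules in degrees $\ge0$. We have $H^0(P)=M$, and the other cohomology modules have finite length. Over $U$, the complex $P$ is a locally split resolution of $M$. The depth assumption on $B$ then gives
$$H^0(P\otimes B)=H^0(U_B,M_B),\qquad H^1(P\otimes B)=H^1(U_B,M_B)=0 .$$

Make $B'=B[[u_1,\dots,u_m]]$ an $S$-algebra by $f(t)\mapsto f(t+u)$. Each $(u)^j/(u)^{j+1}$ is, as an $S$-module, a finite sum of copies of $B$. Since $H^1(P\otimes B)=0$, we can lift cocycles order by order in $u$. Hence
$$H^0(P\otimes_SB')\longrightarrow H^0(P\otimes_SB)$$
is surjective.

As $B$ is complete, the substitution $u_i\mapsto u_i-t_i$ is an automorphism of the $B$-algebra $B'$. So $t_1+u_1,\dots,t_m+u_m$ is a regular sequence in $B'$. It follows that $\operatorname{Tor}^S_i(k,B')=0$ for $i>0$, and the same holds for every module of finite length in place of $k$. The triangle $M\to P\to\tau_{\ge1}P$ now yields $H^0(P\otimes_SB')=M\otimes_SB'$. This proves the surjectivity of (1.8.1).

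The same argument applies to $M^\vee$. Choose generators $v_1,\dots,v_r$ of $M$ and $\ell_1,\dots,\ell_s$ of $M^\vee$. Over $B$, the matrix $(\ell_j(v_i))$ factors as a surjection $B^r\to B^d$ followed by a split injection $B^d\to B^s$. Its $d\times d$ minors therefore generate the unit ideal of $B$. Since $\mathfrak nB\ne B$, one of them is a unit of $S$.

Thus $M$ has a free direct summand of rank $d$. It is torsion-free of rank $d$, so it is free. ∎

## §2. Singularities of small multiplicity

**(2.1) Theorem.** *Let $x$ be a closed point of multiplicity at most $d$ on a normal variety $X$ of dimension $m>4b(d)$. Suppose that $X\setminus\{x\}$ is a local complete intersection; for example, it may be smooth. Then $X$ is a complete intersection at $x$.*

A normal point of multiplicity one is smooth, and $b(d)$ is non-decreasing. So we may assume that the multiplicity is exactly $d\ge2$. We write $b=b(d)\ge1$. The argument occupies (2.2)–(2.7).

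**(2.2)** Choose elements $t_1,\dots,t_m$ generating a reduction of the maximal ideal of $\mathcal O_{X,x}$. Let $A$ be the henselization of $\mathcal O_{X,x}$, and let $S$ be as in (1.5). Then $A$ is a finite $S$-algebra of rank $d$. It is reflexive as an $S$-module, because it is normal.

Away from the closed point, $A$ is a complete intersection, hence Cohen–Macaulay. It therefore defines a locally free sheaf of algebras $\mathcal A$ on $U$. The fibres of $\mathcal A$ are quotients of complete intersections by regular sequences, so they are complete intersections.

Let $\operatorname{Fr}\to U$ be the frame bundle of $\mathcal A$. Taking structure constants gives a $G$-equivariant morphism
$$\varphi:\operatorname{Fr}\longrightarrow T,$$
with $T$ as in (1.2).

It suffices to prove that *$A_0=A/\mathfrak nA$ is a complete intersection of dimension $d$ over $\mathbb C$.* Indeed, $A$ is then free over the regular ring $S$ with a complete intersection as closed fibre. Hence $A$ is a complete intersection, and so is $\mathcal O_{X,x}$.

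**(2.3)** We claim that *there is a prime $\mathfrak p\subset S$ of height at most $b$ such that, for $Z=U_{S/\mathfrak p}$, the image $\varphi(\operatorname{Fr}|_Z)$ lies in a single orbit.*

Among the closed $G$-stable subsets $Y\subset T$ with $\varphi^{-1}(Y)\ne\emptyset$, choose a minimal one. It is irreducible, since $G$ is connected. It contains an orbit, so it has codimension at most $b$.

As $T$ is smooth, every component of $\varphi^{-1}(Y)$ has codimension at most $b$. The set $\varphi^{-1}(Y)$ is $G$-stable, so it is the preimage of a closed subset of $U$. Let $Z=U_{S/\mathfrak p}$ be a component of that subset. Then $\mathfrak p$ has height at most $b$, and $\dim S/\mathfrak p\ge 3b+1\ge4$.

By minimality, $\varphi(\operatorname{Fr}|_Z)$ meets no proper closed $G$-stable subset of $Y$. So it remains to show that $Y$ has a dense orbit.

Suppose that it has none. By Rosenlicht's theorem there is a nonconstant invariant rational function $\psi$ on $Y$. Its domain of definition is $G$-stable and hence contains $\varphi(\operatorname{Fr}|_Z)$. Thus $\psi\circ\varphi$ descends to a regular function on $Z$.

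The normalization of $S/\mathfrak p$ is a normal local domain of dimension at least two, so this function extends across its closed point. Let $c\in\mathbb C$ be the value there. By Krull's principal ideal theorem, the value $c$ is also taken at a non-closed point, and hence at a point of $Z$. So $\varphi(\operatorname{Fr}|_Z)$ meets the closure of $\{\psi=c\}$, which is a proper closed $G$-stable subset of $Y$. This contradiction proves the claim.

**(2.4)** Let $Q$ be an algebra in the orbit just found. The scheme $\operatorname{Fr}|_Z$ is reduced, so $\varphi$ restricts to a morphism $\operatorname{Fr}|_Z\to G/\operatorname{Aut}(Q)$. The algebra isomorphisms between $Q\otimes\mathcal O_Z$ and $\mathcal A|_Z$ therefore form a torsor over $Z$ under $\operatorname{Aut}(Q)$.

Let $H$ be the identity component of $\operatorname{Aut}(Q)$. The quotient of this torsor by $H$ is a finite étale cover of $Z$, and it has a section by (1.5). We obtain an $H$-torsor $\mathcal P$ over $Z$ and an isomorphism of algebras
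$$\mathcal A|_Z\cong\mathcal P\times^HQ . \tag{2.4.1}$$

By (1.3), $H$ is solvable. It is thus an extension of a torus $\mathbb G_m^{\,\rho}$ by a group $H_u$ that is an iterated extension of copies of $\mathbb G_a$. The torus torsor $\mathcal P/H_u$ amounts to line bundles $\mathcal L_1,\dots,\mathcal L_\rho$ on $Z$.

**(2.5)** These data are defined on an affine étale neighborhood $(W,o)$ of the origin of $\mathbb A^m$. We keep the same letters for them:

- $\mathcal A$ is a finite reflexive $\mathcal O_W$-algebra, locally free of rank $d$ outside $o$, with fibre $A_0$ at $o$;
- $\overline Z\subset W$ is a closed subvariety through $o$ of codimension at most $b$;
- $\mathcal P$, the bundles $\mathcal L_j$ and the isomorphism (2.4.1) are defined on $\overline Z\setminus\{o\}$.

Since $m\ge4b+1$, Lemma (1.6) applies. It gives a resolution $g:\widetilde Z\to\overline Z$ and line bundles $\mathcal M_j$. These are numerically trivial on $D=g^{-1}(o)_{\rm red}$ and agree with positive powers of the $g^*\mathcal L_j$ outside $D$.

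Spread everything out over a finitely generated subring $\Lambda\subset\mathbb C$, including $Q$, the action of $H$ and its composition series. Take the geometric fibre over a general closed point of $\operatorname{Spec}\Lambda$. All the properties above persist there. We comment on the three that are not immediate.

- Reflexivity of $\mathcal A$ is expressed by an exact sequence $0\to\mathcal A\to\mathcal O^r\to\mathcal O^s$. By generic freeness it remains exact on a general fibre.
- On a smooth component of $D$, of dimension $q$ and with ample class $\eta$, numerical triviality of $\mathcal M_j$ is equivalent to $\mathcal M_j\eta^{q-1}=\mathcal M_j^2\eta^{q-2}=0$. These numbers are constant in the family.
- The dimension of a finite algebra, and whether it is a complete intersection, are the same at a general closed point as at the generic point. This applies to both $Q$ and $A_0$.

It is therefore enough to prove the assertion of (2.2) for this fibre. In (2.6) and (2.7) we work over $k=\overline{\mathbb F}_p$, and we put $S=\hat{\mathcal O}_{W,o}\cong k[[t_1,\dots,t_m]]$.

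**(2.6)** By (1.7c), each $\mathcal M_j$ has finite order on the scheme-theoretic fibre $g^{-1}(o)$. It is trivial on all the other fibres. So it is $g$-semiample by (1.7b).

The morphism defined by a large multiple of $\mathcal M_j$ contracts the connected components of the fibres of $g$. Hence this multiple descends to a line bundle on the Stein factorization of $g$, which is the normalization $\overline Z^\nu$. Away from the points over $o$, the descended bundle is a positive power of the pull-back of $\mathcal L_j$.

Let $R$ be the completed local ring of $\overline Z^\nu$ at a point over $o$. It is a domain, finite over $S$, of dimension at least four. We have just shown that each $\mathcal L_j$ has finite order on $U_R$.

The scheme $U_{R^+}$ is normal and has an algebraically closed function field, so every finite cover of it has a section. Applying this to the cyclic covers defined by the $\mathcal L_j$, we see that these bundles become trivial on $U_{R^+}$.

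Let $B$ be the completion of $R^+$. By (1.7a), it satisfies the assumptions of (1.8). Over $U_B$ the torsor $\mathcal P/H_u$ is trivial, so $\mathcal P$ reduces to $H_u$. Every $\mathbb G_a$-torsor on $U_B$ is trivial, because $H^1(U_B,\mathcal O)=0$. Going down the composition series of $H_u$, we conclude that $\mathcal P$ is trivial over $U_B$. By (2.4.1), the pull-back of $\mathcal A$ to $U_B$ satisfies
$$\mathcal A_B\cong Q\otimes_k\mathcal O_{U_B} \tag{2.6.1}$$
as a sheaf of algebras.

**(2.7)** Let $\hat A$ be the completed stalk of $\mathcal A$ at $o$. By (2.6.1) and the Freeness Lemma (1.8), $\hat A$ is a free $S$-module. Taking global sections in (2.6.1) now gives an isomorphism of $B$-algebras
$$\hat A\otimes_SB\cong Q\otimes_kB .$$

Let $k'$ be the residue field of a maximal ideal of $B$ containing $\mathfrak nB$. Then $A_0\otimes_kk'\cong Q\otimes_kk'$. Hence $A_0$ is a complete intersection of dimension $d$ over $k$. By (2.5) the same holds in characteristic zero, and Theorem (2.1) follows from (2.2). ∎

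**(2.8) Corollary.** *Let $X$ be a normal variety, and let $\Sigma$ be an irreducible component of the locus where $X$ is not a local complete intersection. If $X$ has multiplicity at most $d$ at some point of $\Sigma$, then $\operatorname{codim}_X\Sigma\le4b(d)$.*

*Proof.* By semicontinuity, the multiplicity at the generic point $\xi$ of $\Sigma$ is at most $d$. After shrinking $X$, choose a morphism $X\to\mathbb A^{\dim\Sigma}$ that is dominant on $\Sigma$. On its generic fibre, $\xi$ is a closed point and is isolated among the points that are not complete intersections.

Extend the ground field of this fibre to its algebraic closure, which is isomorphic to $\mathbb C$. This preserves normality, multiplicities and the property of being a complete intersection. Now apply (2.1) near a point over $\xi$. ∎

*Remark.* Isolated singularities of complex spaces are algebraic [Ar], so (2.1) holds for them too. In particular, an isolated normal singularity of multiplicity $d$ and dimension greater than $4b(d)$ is Gorenstein and smoothable. It is also factorial, by [G; XI, 3.14].

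## §3. Classification and Kodaira energy

**(3.1)** *Definition.* A *type of degree $d$* is a pair of unordered lists of positive integers $(w_1,\dots,w_e;\,a_1,\dots,a_e)$ with the following property. When $y_j$ is given weight $w_j$, there are weighted homogeneous polynomials $\bar f_j\in(y)^2$ of degrees $a_j$ such that
$$\dim_{\mathbb C}\mathbb C[y_1,\dots,y_e]/(\bar f_1,\dots,\bar f_e)=d .$$
For such a type we have $e\le\log_2d$ and $d=\prod a_j/\prod w_j$. The empty type is allowed and has degree one.

**(3.2) Theorem.** *Let $(V,L)$ be a polarized manifold of dimension $n$ and degree $d$. Suppose that $L$ is spanned and $n\ge4b(d)$. Then there is a unique type $(w_j;a_j)$ of degree $d$ such that*
$$\bigoplus_{t\ge0}H^0(V,tL)\cong\mathbb C[x_0,\dots,x_n,y_1,\dots,y_e]/(f_1,\dots,f_e),$$
*where $\deg x_i=1$, $\deg y_j=w_j$, $\deg f_j=a_j$, the $x_i$ have no common zero on $V$, and $f_j\in(x,y)^2$. Moreover $K_V=\kappa\epsilon(V,L)\,L$, with*
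$$\kappa\epsilon(V,L)=\sum_{j=1}^e(a_j-w_j)-n-1 .$$

*Conversely, every type of degree $d$ occurs in every dimension, and the polarized manifolds with such a presentation form one irreducible family.*

*Proof.* Let $R$ be the section ring. Then $\operatorname{Spec}R$ is normal of dimension $n+1$ and smooth outside the vertex. Choose $x_0,\dots,x_n\in H^0(V,L)$ without a common zero. The ring $R$ is finite of rank $d$ over $\mathbb C[x]$, so the vertex has multiplicity at most $d$. By (2.1), $R$ is a complete intersection at the vertex.

In particular $R$ is Cohen–Macaulay, hence free over $\mathbb C[x]$. The quotient $R/(x)$ is a graded complete intersection of dimension $d$ over $\mathbb C$. Take a minimal homogeneous presentation $R/(x)=\mathbb C[y]/(\bar f_1,\dots,\bar f_e)$ and lift the $y_j$ to $R$. By flatness and Nakayama's lemma, the kernel of $\mathbb C[x,y]\to R$ is generated by homogeneous lifts $f_j$ of the $\bar f_j$.

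Since $a_j\ge2$, no $x_i$ occurs as a linear term of $f_j$. The presentation of $R$ is therefore minimal, and this gives the uniqueness of the type. The canonical module of $R$ is $R(\sum a_j-\sum w_j-n-1)$. The formulas for $K_V$ and $\kappa\epsilon$ follow.

For the converse, fix a type and take general $f_j(x,y)\in(x,y)^2$ of degrees $a_j$. Their common zero locus meets $\{x=0\}$ only at the origin. On $\{x\ne0\}$ the relevant linear systems have no base points, so the zero locus is smooth there by Bertini's theorem. The group $\mathbb G_m$ acts freely on this part.

The graded ring is thus a normal complete intersection. It is the section ring of a polarized manifold whose polarization is spanned and has degree $d$. The admissible tuples $(f_j)$ form a nonempty open subset of a vector space, so the family is irreducible. ∎

**(3.3) Corollary.** *Let $\pi:V\to\mathbb P^n$ be a finite surjective morphism of degree $d$ from a smooth variety, with $n\ge4b(d)$. Then $\pi_*\mathcal O_V$ is a direct sum of line bundles. Moreover, for some $e\le\log_2d$, the variety $V$ is the zero scheme of a section of $\bigoplus_{j=1}^e\mathcal O(a_j)$ on the total space of $\bigoplus_{j=1}^e\mathcal O(w_j)$ over $\mathbb P^n$.*

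*Proof.* In the proof of (3.2), take $L=\pi^*\mathcal O(1)$ and let the $x_i$ be the coordinates of $\mathbb P^n$. ∎

**(3.4)** For $n\ge4$, the Kodaira energies of the manifolds in (3.2) are exactly the integers $\ge-n-1$. Indeed, $\sum(a_j-w_j)$ is the degree of the socle of $R/(x)$, so it is non-negative. Projective space and its double covers give all the values.

The log case is equally simple. By the remark in (2.8), every divisor on $V$ is linearly equivalent to an integral multiple of $L$. Hence for a boundary $\Delta$ the log Kodaira energy of [F1] is
$$\kappa\epsilon(V,\Delta,L)=\kappa\epsilon(V,L)+\frac{\Delta\cdot L^{n-1}}{d},$$
and it is an integer when $\Delta$ is integral. So the limit points exhibited in [F1; (3.6)] do not occur in this range.

**(3.5)** *Examples.* The classification of algebras of length at most five gives the following types, where $w$ and $w'$ are arbitrary positive integers.

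| $d$ | types |
|---|---|
| 2 | $(w;2w)$ |
| 3 | $(w;3w)$ |
| 4 | $(w;4w)$, $(w,w';2w,2w')$ |
| 5 | $(w;5w)$, $(2w,3w;5w,6w)$ |

A bound at least linear in $d$ is necessary in both theorems. For $d\ge3$, the Segre variety $\mathbb P^1\times\mathbb P^{d-1}$ has dimension $d$ and degree $d$, and its canonical bundle is not a multiple of the hyperplane class. Its cone is an isolated normal singularity of multiplicity $d$ and dimension $d+1$ that is not Gorenstein.

**(3.6)** The logarithm in $b(d)$ enters only through the codimension of the orbits in (1.2). It cannot be removed at that step: the algebra $\mathbb C[y_1,\dots,y_e]/(y_1^2,\dots,y_e^2)$ has $d=2^e$ and an automorphism group of dimension $\frac12d\log_2d$. A coarser stratification than the one by orbits might do better, and we propose the following.

**Conjecture.** *There is an absolute constant $C$ such that Theorem (2.1) holds whenever $m\ge Cd$.*
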